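\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\newcommand{\e}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\bar{\sigma}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The Parisi formula for arbitrary configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain a formula for the free energy of the mixed $p$-spin models with vector spins for an arbitrary reference measure on the configurations. No product structure, symmetry or convexity is assumed, and the error is uniform over the measure and the dimension. The configuration space can always be cut into a bounded number of pieces so that the free energy is the largest of their Parisi-type functionals. Cutting is necessary in general, and unnecessary for the orbit of a group. At zero temperature, this gives the expected supremum of a Gaussian tensor over a product of arbitrary sets to leading order, which is a sharp form of Chevet's inequality.
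\end{abstract}

\section{Introduction}

In \cite{PVS}, Panchenko computed the free energy of the mixed even $p$-spin models whose spins are vectors with any compactly supported prior. Like the original Parisi formula \cite{Parisi,Guerra,TPF}, his result expresses the free energy of a nonlinear Gaussian Hamiltonian through free energies of the same spins in \emph{linear} random fields. The spins are independent under the reference measure, and the cavity method behind the lower bound depends on this. Guerra's upper bound, however, makes sense for every reference measure, and one can ask if the Parisi formula is really a general fact about Gaussian processes. We will show that it is, provided that it is combined with a union bound over a bounded number of sets.

The setting is as follows. Fix $\kappa\geq 1$. For any $d\geq 1$, the configurations are the elements of
\[
B=\bigl\{\sigma=(\sigma(1),\ldots,\sigma(\kappa))\in(\Reals^d)^\kappa \mid |\sigma(k)|\leq 1\mbox{ for all }k\leq\kappa\bigr\},
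\]
and their overlap is the matrix $R(\sigma,\tau)=(\sigma(k)\cdot\tau(k'))_{k,k'\leq\kappa}$. A dot stands for the Euclidean scalar product of vectors or matrices, $|\cdot|$ is the corresponding norm, and $\kappa\times\kappa$ matrices act on $(\Reals^d)^\kappa$ through the index $k$. Let
\[
\xi(A)=\sum_{p\geq 1}\Lambda_p\cdot A^{\otimes p},
\]
where $\Lambda_p$ are symmetric positive-semidefinite $\kappa^p\times\kappa^p$ matrices with $\sum_p p^2\kappa^p|\Lambda_p|<\infty$. Given a real number $N\geq 1$, unrelated to $d$, let $H_N$ be the centered Gaussian process on $B$ with
\[
\e H_N(\sigma)H_N(\tau)=N\xi\bigl(R(\sigma,\tau)\bigr).
\]
Let $\mu$ be \emph{any} probability measure on $B$. For a measurable set $S\subseteq B$, define
\[
F_N(S)=\frac1N\,\e\log\int_S\exp H_N(\sigma)\,d\mu(\sigma),\qquad F_N=F_N(B).
\]

\noindent\textbf{Example.} The model of \cite{PVS} corresponds to $d=N$, a rescaled product measure $\mu$, and $\xi(A)=\sum_{p,k,k'}\beta_p(k)\beta_p(k')A_{k,k'}^p$. The non-convex choice $\xi(A)=A_{1,1}A_{2,2}$ gives the bipartite model. The measure $\mu$ may also be uniform on a code, on the permutation matrices or on the orthogonal group, or it may be the Gibbs measure of any other spin system.

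\medskip
Let $\Gamma_\kappa$ be the cone of symmetric positive-semidefinite $\kappa\times\kappa$ matrices with its usual order. The form of $\xi$ shows that $\nabla\xi$ is a non-decreasing map from $\DD=\{A\in\Gamma_\kappa\mid A_{k,k}\leq 1\mbox{ for all }k\}$ to $\Gamma_\kappa$. Fix any compact convex set $\QQ\subseteq\Gamma_\kappa$ that contains $0$ and $\nabla\xi(\DD)$. We write $\Pi(\DD)$ and $\Pi(\QQ)$ for the sets of non-decreasing paths on $[0,1]$ with values in $\DD$ and in $\QQ$.

Consider a step path $q(x)=\sum_{j:\zeta_j\leq x}a_j$, where $0<\zeta_1<\ldots<\zeta_m\leq 1$ and $a_j\in\Gamma_\kappa$. With independent standard Gaussian vectors $g_j\in(\Reals^d)^\kappa$, set
\[
X_m=\log\int_S\exp\Bigl(\sqrt N\sum_{j\leq m}a_j^{1/2}g_j\cdot\sigma+\frac N2\bigl(\xi(R(\sigma,\sigma))-q(1)\cdot R(\sigma,\sigma)\bigr)\Bigr)d\mu(\sigma)
\]
and, integrating one vector at a time,
\begin{equation}\label{rec}
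X_{j-1}=\frac1{\zeta_j}\log\e_{g_j}\exp\zeta_jX_j .
\end{equation}
Then $\Psi(S,q)=X_0/N$ is the free energy of $S$ in the linear fields. It satisfies
\begin{equation}\label{lip}
|\Psi(S,q)-\Psi(S,q')|\leq\frac\kappa2\int_0^1|q(x)-q'(x)|\,dx
\end{equation}
(see Section \ref{Srec}), so it extends to all $q\in\Pi(\QQ)$. We define
\begin{align*}
J(S,\pi,q)&=\Psi(S,q)+\frac12\int_0^1\bigl(\pi(x)\cdot q(x)-\xi(\pi(x))\bigr)dx,\\
\PP(S)&=\inf_{\pi\in\Pi(\DD)}\ \sup_{q\in\Pi(\QQ)}J(S,\pi,q).
\end{align*}
These quantities increase with $S$, and we set them equal to $-\infty$ on null sets. The usual Parisi functional is $J(S,\pi,\nabla\xi(\pi))$. Here is the main result of the paper.

\begin{theorem}\label{Th1}
For every $\eps>0$ there exists $n$, depending only on $\eps,\kappa,\xi$ and $\QQ$, such that the following statements hold for all $N\geq n$, all $d$ and all $\mu$.
\begin{itemize}
\item[(a)] $F_N(S)\leq\PP(S)+\eps$ for every measurable $S\subseteq B$.
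\item[(b)] There is a partition of $B$ into at most $n$ sets $S_i$ such that $\max_i\PP(S_i)\leq F_N+\eps$.
\end{itemize}
Consequently, uniformly over $d$ and $\mu$,
\begin{equation}\label{main}
F_N=\inf_{(S_i)}\ \max_i\ \PP(S_i)+o(1)\quad\mbox{as }N\to\infty,
\end{equation}
where the infimum is over measurable partitions of $B$ into at most $N$ sets. If $\xi$ is convex on $\DD$, all of this remains true with $\PP(S)$ replaced by $\inf_{\pi\in\Pi(\DD)}J(S,\pi,\nabla\xi(\pi))$.
\end{theorem}

The partition does not depend on the disorder. It takes the place of the supremum over the self-overlap in \cite{PVS}, but it can be needed even when the self-overlap is constant. For instance, let $\kappa=1$ and $\xi(x)=x^2$. Put mass $1-e^{-N/2}$ on one vector of an orthonormal basis, spread the remaining mass evenly over the others, and let $d\to\infty$ and then $N\to\infty$. By the law of large numbers, $F_N\to0$, while the Parisi functionals of the two parts tend to $\frac12\int(1-\pi)^2$ and $\frac12\int\pi^2$. Therefore, the Parisi formula for the whole space is at least $1/8$ in the limit. Symmetry rules this out.

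\begin{theorem}\label{Th2}
If $\mu$ is the invariant probability measure on an orbit in $B$ of a compact subgroup of $O(d)$, then $F_N=\PP(B)+o(1)$, uniformly over $d$ and all such $\mu$.
\end{theorem}

In particular, along any sequence of orbits for which the linear free energies $\Psi(B,q)$ converge, $F_N$ converges too. If $\mu$ is invariant and is carried by $e^{o(N)}$ orbits, as is the case for a product of $N$ copies of a finitely supported prior, then the orbits form an asymptotically optimal partition.

Our last result is about suprema, and it contains no large parameter other than the size of the set itself. Let $T$ be any subset of the product $(S^{d-1})^\kappa$ of unit spheres, and let
\[
w=w(T)=\e\sup_{\sigma\in T}g\cdot\sigma
\]
be its Gaussian width. Suppose that $\xi$ is a polynomial with non-negative coefficients in the diagonal entries of $A$, in which all of these entries appear. We regard $\xi$ as a function on $\Reals^\kappa$, identify vectors with diagonal matrices, and write $\one=(1,\ldots,1)$ and $b=\nabla\xi(\one)$. Let $H=H_1$. The main example is the Gaussian tensor $H(\sigma)=G\cdot\sigma(1)\otimes\cdots\otimes\sigma(\kappa)$.

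Consider a step path $q(y)=\sum_{j:y_j\leq y}a_j$ on $[0,\infty)$, where $0<y_1<\ldots<y_m$, $a_j\in\Reals_+^\kappa$ and $\sum_ja_j=b$. For $S\subseteq T$, run the recursion (\ref{rec}) with $y_j$ in place of $\zeta_j$, starting from $X_m=\sup_{\sigma\in S}\sum_ja_j^{1/2}g_j\cdot\sigma$, and set $W(S,q)=X_0-\frac12\sum_jy_j\,a_j\cdot\one$. Define
\begin{equation}\label{Gdef}
\GG(S)=\inf_\pi\sup_q\Bigl(W(S,q)+\frac12\int_0^\infty\bigl(\xi(\one)-\xi(\pi)-q\cdot(\one-\pi)\bigr)dy\Bigr),
\end{equation}
where $\pi\colon[0,\infty)\to[0,1]^\kappa$ is non-decreasing and eventually equal to $\one$.

\begin{theorem}\label{Th3}
Uniformly over $d$ and $T$, as $w\to\infty$,
\[
\e\sup_{\sigma\in T}H(\sigma)=\inf_{(S_i)}\ \max_i\ \GG(S_i)+o(w),
\]
where the infimum is over partitions of $T$ into at most $w$ sets. An error $\eps w$ is achieved with a number of sets that depends only on $\eps$ and $\xi$. If $T$ is an orbit of a compact subgroup of $O(d)^\kappa$, then $\e\sup_TH=\GG(T)+o(w)$.
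\end{theorem}

For a Gaussian tensor and $T=T_1\times\cdots\times T_\kappa$, freezing all coordinates but one gives $\e\sup_TH\geq w/\kappa$, so the error is a factor $1+o(1)$. When $\kappa=2$, Chevet's inequality \cite{Chevet,Gordon} locates this supremum only between $w/2$ and $w$. Subsets of the unit ball reduce to subsets of the sphere by slicing at the radii $(1+\eps)^{-i}$, because the tensor is multilinear and the standard deviations of the suprema over the slices are summable. Thus, Theorem \ref{Th3} gives the leading order of the expected norm of a Gaussian matrix acting between any two normed spaces, whenever this norm is large compared to the largest standard deviation of the process that defines it. Of course, $\Psi$ and $W$ are explicit only when the linear problem can be solved. This cannot be avoided, since $\xi$ itself may be linear.

Let us describe the earlier work. Mourrat \cite{M1,M2} proposed a Hamilton--Jacobi equation for non-convex models and proved a one-sided bound that does not need a product measure. Part (a) of Theorem \ref{Th1} is close to that bound, and the main new statement is part (b). For product measures, Chen and Mourrat \cite{CM} showed that the limit of the free energy, if it exists, is a critical value of $J$. Formulas of the inf-sup type used here were recently proved for multi-species Ising models by Chen, Issa and Mourrat \cite{CIM} and by Boursier and Mourrat \cite{BM}, and for spherical models in \cite{CMs,Cs}. These papers rest on the concavity of $\Psi$ (convexity, in their sign convention) for the particular spins, and the idea that a constraint on the magnetization restores it comes from \cite{BM}. Ho \cite{Ho}, building on a Brascamp--Lieb argument of Aronow and Lopatto, proved that the free energy converges for all compactly supported product priors, and Chen, Ho and Issa \cite{CHI} gave a representation of this limit. All of these identifications of the limit concern independent or spherical spins. For bilinear processes over general sets, replica symmetry breaking formulas were proposed by Stojnic \cite{Stojnic}. The general theory of Gaussian processes, through Talagrand's majorizing measure theorem \cite{Tbook}, covers all sets but gives suprema only up to a constant factor.

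There are no coordinates in our setting, so the proof uses no cavity computation. After recalling some identities in Section \ref{Srec}, we show in Section \ref{Sconc} that a Gaussian free energy is concave in the covariance once the averaged law of the configuration is prescribed. In Section \ref{Sdec} we cut an arbitrary space into pieces on which this constraint costs almost nothing. On such pieces the overlaps concentrate (Section \ref{Sover}), which gives matching upper and lower bounds (Section \ref{Sbounds}). Theorem \ref{Th3} is proved in Section \ref{Ssup}.

\section{Recursive averages}\label{Srec}

\noindent\textbf{Remark.} Constants denoted by $L$ depend only on $\kappa,\xi$ and $\QQ$, and constants denoted by $L_r$ may also depend on the integer $r$ introduced in Section \ref{Sdec}. Their values vary from line to line, but they never depend on $N$, $d$ or $\mu$.

\medskip
Let $S$ be a finite set, let $V\in\Reals^S$, and let $z_1,\ldots,z_m\in\Reals^S$ be independent centered Gaussian vectors with covariances $C=(C_1,\ldots,C_m)$. Start from
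\[
X_m=\log\sum_{\sigma\in S}\exp\Bigl(V(\sigma)+\sum_{j\leq m}z_j(\sigma)\Bigr),
\]
apply (\ref{rec}), and denote $\Phi_S(C,V)=X_0$. Consider the probability measure on $(z_1,\ldots,z_m,\sigma)$ whose density with respect to the Gaussian law and the counting measure is
\[
\prod_{j\leq m}e^{\zeta_j(X_j-X_{j-1})}\,\exp\Bigl(V(\sigma)+\sum_{j\leq m}z_j(\sigma)-X_m\Bigr).
\]
We write $\bE$ for the corresponding expectation, $\bE_j$ and $\Var_j$ for the conditional expectation and variance given the first $j$ levels, and $\la\,\cdot\,\ra_j$ for the average over two independent samples $\sigma^1,\sigma^2$ from the conditional law of $\sigma$ given these levels. Set $\zeta_{m+1}=1$. The following facts are standard.

\begin{lemma}\label{Lrec}
(i) If a function $Y(z_1,\ldots,z_m,\sigma)$ with values in $[-\infty,\infty)$ is added to the exponent in $X_m$, the new value $X_0^Y$ satisfies
\begin{equation}\label{tilt}
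\zeta_1^{-1}\log\bE e^{\zeta_1Y}\leq X_0^Y-X_0\leq\log\bE e^Y .
\end{equation}
(ii) For $u\in\Reals^S$, we have $\nabla_V^2X_j(u,u)\geq\zeta_1\Var_j u(\sigma)$.

\noindent
(iii) If $C_j$ moves in the direction of a symmetric matrix $D$, and $V(\sigma)$ moves in the direction $-D(\sigma,\sigma)/2$, then the derivative of $X_{j-1}$ is
\begin{equation}\label{der}
-\frac12\sum_{i=j}^m(\zeta_{i+1}-\zeta_i)\,\bE_{j-1}\bigl\la D(\sigma^1,\sigma^2)\bigr\ra_i,
\end{equation}
and the derivative of $X_0$ is the $\bE$-expectation of (\ref{der}).
\end{lemma}

\begin{proof}
We have $X_m^Y-X_m=\log\bE_me^Y$ and $X^Y_{j-1}-X_{j-1}=\zeta_j^{-1}\log\bE_{j-1}\exp\zeta_j(X^Y_j-X_j)$. By Jensen's inequality, replacing all exponents by $\zeta_1$ or by $1$ gives (i).

Let $G_j\in\Reals^S$ be the conditional law of $\sigma$ given $j$ levels, and let $G_{m+1}$ be the point mass at $\sigma$. Differentiating (\ref{rec}) gives $\nabla X_j=G_j$ and
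\[
\nabla^2X_j=\sum_{i=j+1}^{m+1}\zeta_i\,\bE_j\bigl(G_iG_i^T-G_{i-1}G_{i-1}^T\bigr).
\]
Each term is the covariance of a martingale increment, which proves (ii). By Gaussian integration by parts, the derivative of $X_{j-1}$ in $C_j$ equals $\frac12D\cdot\bE_{j-1}(\nabla^2X_j+\zeta_jG_jG_j^T)$. After summation by parts, the term containing $G_{m+1}$ is cancelled by the change in $V$, and (\ref{der}) remains.
\end{proof}

Part (i) holds with the same proof when the sum over $\sigma$ is an integral. Part (iii) implies (\ref{lip}) for finitely supported $\mu$. If we move each point of $B$ to a nearest point of a finite $\omega$-net, all covariances change by at most $LN\omega$. By Gaussian interpolation, $F_N(S)$ and $\Psi(S,q)$ then change by at most $L\omega$, uniformly over $S$ and $q\in\Pi(\QQ)$. Hence (\ref{lip}) holds in general, and it is enough to prove Theorem \ref{Th1} for finitely supported measures.

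We also note that, for any partition $S_1,\ldots,S_n$ of $B$, Gaussian concentration gives
\begin{equation}\label{union}
F_N\leq\max_{i\leq n}F_N(S_i)+\frac{\log n}N+L\sqrt{\frac{\log n}N}.
\end{equation}

\section{Concavity at a fixed marginal}\label{Sconc}

For a probability vector $\rho$ on a finite set $S$ with positive entries, let
\[
\Phi^\rho(C)=\inf_{V\in\Reals^S}\bigl(\Phi_S(C,V)-\rho\cdot V\bigr).
\]
At the minimizer, the law of $\sigma$ under $\bE$ is equal to $\rho$.

\begin{lemma}\label{Lconc}
If $0<\zeta_1<\ldots<\zeta_m<1$, then $\Phi^\rho$ is jointly concave in $(C_1,\ldots,C_m)$.
\end{lemma}

We will deduce this from a Brascamp--Lieb inequality with a matrix weight. Inequalities of this kind are due to Raufi \cite{Raufi} and Cordero-Erausquin \cite{CE}. We prove the case that we need by H\"ormander's $L^2$ method, as in \cite{CE}. For $x\in\Reals^S$, let $p=p(x)$ be the probability vector proportional to $(e^{x(\sigma)})$, and let $K=\mathrm{diag}(p)-pp^T$. Thus $K(u,v)=u^TKv$ is the covariance under $p$ of two functions on $S$.

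\begin{lemma}\label{LBL}
If a random vector $x\in\Reals^S$ is the sum of a vector with a log-concave law and an independent non-degenerate Gaussian vector, then, for every symmetric matrix $D$,
\[
\min_{v\in\Reals^S}\e K(Dp-v,Dp-v)\leq\frac12\,\e\tr(DKDK).
\]
\end{lemma}

\begin{proof}
We work on the space $E$ of functions on $S$ modulo constants, on which $K$ is positive definite. Fix a basis $(e_i)$ of $E$ and let $\partial_i$ be the corresponding partial derivatives. By Pr\'ekopa's theorem, the image of $x$ in $E$ has a density $e^{-U}$ with $U$ smooth and convex. For maps $f,h\colon E\to E$, let $(f,h)=\e K(f,h)$ and $\|f\|^2=(f,f)$.

Write $\bar u=p\cdot u$. The derivative of $K(u,v)$ in the direction $e_i$ is the third cumulant of $e_i,u,v$ under $p$, which equals $K(e_iu-\bar e_iu-\bar ue_i,v)$ with the pointwise product $e_iu$. Therefore, the adjoint of $\partial_i$ is $\partial_i^*=-\partial_i-A_i$, where
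\[
A_iu=e_iu-\bar e_iu-\bar ue_i-(\partial_iU)u,\qquad
-(\partial_jA_i)u=K(e_i,e_j)u+K(u,e_j)e_i+(\partial_i\partial_jU)u.
\]
Let $\LL=\sum_i\partial_i^*\partial_i$. Take a smooth compactly supported map $h$, put $h_i=\partial_ih$, and let $M$ be the symmetric part of the matrix $\sum_ih_ie_i^T$. Since $\partial_j\partial_i^*=\partial_i^*\partial_j-\partial_jA_i$,
\[
\|\LL h\|^2=\sum_{i,j}\|\partial_i\partial_jh\|^2+\e\sum_{i,j}\Bigl(K(e_i,e_j)K(h_i,h_j)+K(h_i,e_j)K(e_i,h_j)+\partial_i\partial_jU\,K(h_i,h_j)\Bigr).
\]
The first two terms under the expectation add up to $2\tr(KMKM)$, and the sum of the last terms is non-negative by the convexity of $U$. Hence $\|\LL h\|^2\geq2\e\tr(KMKM)$.

For $f=Dp$ we have $\partial_if=DKe_i$, and the Cauchy--Schwarz inequality gives
\[
(f,\LL h)=\sum_i(\partial_if,h_i)=\e\tr(KDKM)\leq\Bigl(\frac12\e\tr(DKDK)\Bigr)^{1/2}\|\LL h\|.
\]
It remains to check that the maps $\LL h$ are dense in the orthogonal complement of the constant maps. If $\|u\|<\infty$ and $u$ is orthogonal to all $\LL h$, then $u$ is smooth by elliptic regularity and $\LL u=0$. Testing this equation against $\chi^2u$ for a scalar cutoff function $\chi$, we get $\sum_i\|\chi\partial_iu\|^2\leq4\sum_i\|(\partial_i\chi)u\|^2$. Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$ shows that $u$ is constant.
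\end{proof}

\begin{proof}[Proof of Lemma \ref{Lconc}]
First, let $Y\in\Reals^S$ have a log-concave law, let $z$ be an independent centered Gaussian vector with covariance $C$, and let
\[
\varphi(C,V)=\e\log\sum_\sigma\exp\bigl(V(\sigma)+Y(\sigma)+z(\sigma)\bigr).
\]
We claim that $\varphi^\rho(C)=\inf_V(\varphi(C,V)-\rho\cdot V)$ is concave. This function is continuous, so we may suppose that $C$ is positive definite. Since $\varphi\geq\max_\sigma(V(\sigma)+\e Y(\sigma))$, the expression being minimized is coercive modulo constants and has a minimizer $V$.

The derivatives of $\log\sum_\sigma e^{x(\sigma)}$ are the cumulants of the indicator vector $1_\sigma$ under $p$. Set $Q(\sigma)=(1_\sigma-p)^TD(1_\sigma-p)$. By the heat equation, the second derivative of $\varphi(C+sD,V+sv)$ at $s=0$ equals
\[
\e\Bigl(\frac14\bigl(\Var_pQ-2\tr(DKDK)\bigr)+\Cov_p(Q,v)+\Var_pv\Bigr)
=\e\Var_p\Bigl(\frac Q2+v\Bigr)-\frac12\e\tr(DKDK).
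\]
Up to a term independent of $\sigma$, we have $Q(\sigma)/2=D(\sigma,\sigma)/2-(Dp)(\sigma)$. By Lemma \ref{LBL}, this second derivative is non-positive for some $v$. Thus, along every line and at every point, $\varphi^\rho$ is touched from above by a smooth function with non-positive second derivative at that point. A continuous function with this property is concave.

Next, we pass to the Ruelle probability cascades. To each vertex of depth $j-1$ in the tree with leaves $\mathbb N^m$, attach an independent sequence $\tau_1<\tau_2<\ldots$ of arrival times of a unit Poisson process, and give its $i$th child the weight $\tau_i^{-1/\zeta_j}$. To each vertex of depth $j$, attach an independent copy of $z_j$. For a leaf $\alpha$, let $v_\alpha$ be the product of the weights and let $z(\cdot,\alpha)$ be the sum of the Gaussian vectors along the path to $\alpha$. It is well known (see Section 2.3 in \cite{SKmodel}) that
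\begin{equation}\label{RPC}
\e\log\sum_{\alpha}\sum_{\sigma}v_\alpha\exp\bigl(V(\sigma)+z(\sigma,\alpha)\bigr)=\Phi_S(C,V)+c,
\end{equation}
where $c=\e\log\sum_\alpha v_\alpha$ is finite. Let $\varphi_\ell(C,V)$ be the left hand side with only the first $\ell$ children kept at each vertex.

Relabel these children in a uniformly random order, which does not affect $\varphi_\ell$. The arrival times become $\tau_{\ell+1}u_1,\ldots,\tau_{\ell+1}u_\ell$, with independent uniform variables $u_i$ on $[0,1]$. Both $\log\tau_{\ell+1}$ and $\log u_i$ have log-concave densities, so $Y(\sigma,\alpha)=\log v_\alpha$ has a log-concave law. We apply the claim on the set $S\times\{1,\ldots,\ell\}^m$, with the product of $\rho$ and the uniform measure. The model is invariant under the automorphisms of the tree and, by convexity in the potential, the infimum can be restricted to potentials that do not depend on $\alpha$. The covariance of $z(\sigma,\alpha)$ is linear in $(C_1,\ldots,C_m)$. Therefore, $\inf_V(\varphi_\ell(C,V)-\rho\cdot V)$ is concave in $C$. As $\ell\to\infty$, the functions $\varphi_\ell$ increase to (\ref{RPC}), and the infima converge by coercivity and Dini's theorem.
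\end{proof}

\section{Decomposition of the configuration space}\label{Sdec}

Suppose that $\mu$ has finite support, and consider only subsets of this support. Fix $r\geq2$ and take $m=r-1$ and $\zeta_j=j/r$. Let $L_0=\kappa+\max_{A\in\QQ}\tr A$ and
\[
\Theta=\bigl\{\theta=(t,a_1,\ldots,a_m)\mid 0\leq t\leq2,\ a_j\in\Gamma_\kappa,\ \tr a_j\leq4L_0\bigr\}.
\]
For $\theta\in\Theta$, we put the Hamiltonian on the first level of the recursion,
\[
z_1(\sigma)=\sqrt tH_N(\sigma)+\sqrt Na_1^{1/2}g_1\cdot\sigma,\qquad z_j(\sigma)=\sqrt Na_j^{1/2}g_j\cdot\sigma\ \mbox{ for }j\geq2.
\]
Let $C_\theta$ be the covariances of these vectors, and define
\[
V_\theta(\sigma)=\log\mu(\sigma)+\frac N2\Bigl((1-t)\xi(R(\sigma,\sigma))-\sum_{j\leq m}a_j\cdot R(\sigma,\sigma)\Bigr),\qquad
f(S,\theta)=\frac1N\Phi_S(C_\theta,V_\theta).
\]
Both $C_\theta$ and $V_\theta$ are affine in $\theta$. By (\ref{der}), $f(S,\cdot)$ is $L_r$-Lipschitz whatever the weights $\mu(\sigma)$ are. Comparing with $\theta=0$, we get $|f(S,\theta)-N^{-1}\log\mu(S)|\leq L_r$.

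Let us call a set $S$ \emph{$\delta$-regular} if $f(S,\cdot)$ is within $\delta$ of a concave function, uniformly on $\Theta$. Both $F_N(S)$ and $\PP(S)$ are at most $N^{-1}\log\mu(S)+L$, so we can fix a constant $L_1$ such that both are at most $-1$ when $\mu(S)\leq e^{-L_1N}$. Such sets will be called \emph{negligible}.

\begin{lemma}\label{Ldec}
For any $r\geq2$ and $\delta>0$ there exists $n$, independent of $N$, $d$ and $\mu$, such that the support of $\mu$ has a partition into at most $n$ sets, each of which is $\delta$-regular or negligible.
\end{lemma}

\begin{proof}
Take a small $\omega>0$ and a finite $\omega$-net $\Theta_0$ of $\Theta$. We first describe how to split one set $S$. Let $\rho_\theta$ be the law of $\sigma$ under $\bE$ in the model on $S$ with parameter $\theta$. Divide the real line into $(-\infty,-\omega)$, $(L_1,\infty)$ and finitely many intervals of length at most $\omega$. Put two points of $S$ in the same class if, for every $\theta\in\Theta_0$, the function
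\[
\sigma\mapsto\frac1N\log\frac{\rho_\theta(\sigma)}{\mu(\sigma\mid S)}
\]
sends them to the same interval. The number of classes is bounded in terms of $r$ and $\omega$. A class that uses the interval $(L_1,\infty)$ is negligible. For any other class $S'$ there are two possibilities.

The first is that $\rho_\theta(S')\leq e^{-\omega N}$ for some $\theta\in\Theta_0$, which includes the classes that use $(-\infty,-\omega)$. Then the upper bound in (\ref{tilt}), with $e^Y$ equal to the indicator of $S'$, gives
\begin{equation}\label{drop}
f(S',\theta)\leq f(S,\theta)-\omega.
\end{equation}

Otherwise, $\rho=\mu(\cdot\mid S')$ satisfies $\rho_\theta\geq e^{-2\omega N}\rho$ for all $\theta\in\Theta_0$. Take any $Y\in\Reals^{S'}$ and extend it by $-\infty$ to $S$. The lower bound in (\ref{tilt}) and Jensen's inequality give
\[
\Phi_{S'}(C_\theta,V_\theta+Y)\geq Nf(S,\theta)+r\log\sum_{\sigma\in S'}\rho_\theta(\sigma)e^{Y(\sigma)/r}\geq Nf(S',\theta)-2r\omega N+\rho\cdot Y.
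\]
Therefore, the function
\[
h(\theta)=\frac1N\inf_Y\bigl(\Phi_{S'}(C_\theta,V_\theta+Y)-\rho\cdot Y\bigr)=\frac1N\bigl(\Phi^\rho(C_\theta)+\rho\cdot V_\theta\bigr)
\]
lies between $f(S',\theta)-2r\omega$ and $f(S',\theta)$ on $\Theta_0$. It is concave by Lemma \ref{Lconc}, and it is $L_r$-Lipschitz as an infimum of such functions. If $\omega$ is small enough in terms of $r$ and $\delta$, the class $S'$ is $\delta$-regular.

Now split the whole support, and keep splitting those classes that are neither regular nor negligible. By (\ref{drop}) and the monotonicity of $f$ in $S$, the sum $\sum_{\theta\in\Theta_0}f(S,\theta)$ decreases by at least $\omega$ from one generation of such classes to the next. It starts below $L_r|\Theta_0|$, and on sets that are not negligible it is at least $-(L_1+L_r)|\Theta_0|$. Hence the number of generations is bounded in terms of $r$ and $\omega$.
\end{proof}

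\section{Concentration of the overlaps}\label{Sover}

Fix a $\delta$-regular set $S$ and write $f(\theta)=f(S,\theta)$. We assume that $\delta+1/N$ is small enough, depending on $r$, and denote by $\Delta$ any quantity of the form
\[
\Delta=Lr^{-1/2}+L_r(\delta+1/N)^{1/2}.
\]
Under the measure of Section \ref{Srec}, consider the martingale $\bs_j=\bE_j\sigma$ for $0\leq j\leq m$, with $\bs_{m+1}=\sigma$, and let
\[
P_j=R(\bs_j,\bs_j),\qquad\gamma_j=\gamma_j(\theta)=\bE P_j,\qquad s_j^2=\bE|\bs_j-\bs_{j-1}|^2.
\]
Then $\gamma_j$ is a non-decreasing sequence in $\DD$, and $\sum_js_j^2\leq\kappa$. Since $\la R(\sigma^1,\sigma^2)\ra_j=P_j$, in the variables $t$ and $q_j=a_1+\ldots+a_j$ the formula (\ref{der}) becomes
\begin{equation}\label{grad}
\nabla_{q_j}f=-\frac{\gamma_j}{2r},\qquad\partial_tf=-\frac1{2r}\sum_{j=1}^m\bE\bigl\la\xi(R(\sigma^1,\sigma^2))\bigr\ra_j.
\end{equation}

\begin{lemma}\label{Lover}
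If $a_j\geq r^{-2}I$ and $\tr a_j\leq L_0$ for all $j$, then
\[
\Bigl|\partial_tf(\theta)+\frac1{2r}\sum_{j=1}^m\xi(\gamma_j)\Bigr|\leq\Delta.
\]
\end{lemma}

\begin{proof}
We first compare the overlap with $P_j$. For $1\leq j<m$, given $j$ levels, $g_{j+1}$ has a density proportional to $\exp(-|g_{j+1}|^2/2+\zeta_{j+1}X_{j+1})$. Its Fisher information matrix is non-negative and, by integration by parts, equals $I-\zeta_{j+1}\bE_j\nabla^2_{g_{j+1}}X_{j+1}$. Together with Lemma \ref{Lrec}(ii) and $a_{j+1}\geq r^{-2}I$, this implies that
\[
\bE_j\Var_{j+1}(u\cdot\sigma)\leq\frac{r^4}N|u|^2\quad\mbox{for all }u\in(\Reals^d)^\kappa.
\]
Hence, for every $\tau\in B$,
\[
\bE_j|R(\sigma-\bs_j,\tau)|^2\leq L\bE_j|\bs_{j+1}-\bs_j|^2+L_r/N,
\]
which is also obviously true for $j=m$. Writing $R(\sigma^1,\sigma^2)-P_j=R(\sigma^1-\bs_j,\sigma^2)+R(\bs_j,\sigma^2-\bs_j)$ and using the conditional independence of the two samples, we get
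\begin{equation}\label{c1}
\bE\bigl\la|R(\sigma^1,\sigma^2)-P_j|\bigr\ra_j\leq Ls_{j+1}+L_rN^{-1/2}.
\end{equation}

Next, we use regularity to compare $P_j$ with $\gamma_j$. Take $2\leq j\leq m$ and a symmetric matrix $M$ with $|M|\leq1$. For $|s|\leq1$, replace $a_j^{1/2}g_j$ by $(I+sM)a_j^{1/2}g_j$, which amounts to replacing $a_j$ by $(I+sM)a_j(I+sM)$. Call the new parameter $\theta(s)\in\Theta$. The midpoint of $\theta(s)$ and $\theta(-s)$ is within $Ls^2$ of $\theta$, so
\begin{equation}\label{second}
f(\theta(s))+f(\theta(-s))-2f(\theta)\leq L_rs^2+4\delta.
\end{equation}
After adding $LNs^2$, the exponent in $X_m$ becomes convex in $s$, and the recursion preserves convexity. Therefore, $X_{j-1}(s)\geq X_{j-1}(0)+sX'-LNs^2$, where, by (\ref{der}),
\[
X'=-\frac N{2r}(Ma_j+a_jM)\cdot U_j,\qquad U_j=\sum_{i=j}^m\bE_{j-1}P_i.
\]
The lower bound in (\ref{tilt}), with $Y=X_{j-1}(s)-X_{j-1}(0)$, gives
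\[
r\log\bE\exp\frac{s(X'-\bE X')}r\leq N\bigl(f(\theta(s))-f(\theta)\bigr)-s\bE X'+LNs^2.
\]
The left hand side is non-negative. Adding the inequalities for $s$ and $-s$ and using (\ref{second}), we see that each left hand side is at most $N(L_rs^2+4\delta)$. Since $e^{|x|}\leq e^x+e^{-x}$, Jensen's inequality yields, for $s>0$,
\[
\frac1N\bE|X'-\bE X'|\leq L_rs+\frac{4\delta}s+\frac{r\log2}{sN}.
\]
Choose $s=(\delta+1/N)^{1/2}$. The map $M\mapsto Ma_j+a_jM$ on symmetric matrices has an inverse of norm at most $r^2$, so $\bE|U_j-\bE U_j|\leq L_rs$. This also holds for the non-random matrices $U_1$ and $U_{m+1}=0$. Now,
\[
\bE_{j-1}P_j=U_j-\bE_{j-1}U_{j+1},\qquad\bE|P_j-\bE_{j-1}P_j|\leq2\bE|P_j-P_{j-1}|\leq Ls_j,
\]
and we conclude that $\bE|P_j-\gamma_j|\leq Ls_j+L_rs$ for $1\leq j\leq m$. Since $\xi$ is Lipschitz and $r^{-1}\sum_js_j\leq(\kappa/r)^{1/2}$, the lemma follows from this, (\ref{c1}) and (\ref{grad}).
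\end{proof}

\section{Upper and lower bounds}\label{Sbounds}

We keep the notation of the previous section. Call a path \emph{discrete} if it vanishes on $[0,1/r)$ and is constant on each interval $[j/r,(j+1)/r)$. By monotonicity, every path in $\Pi(\DD)$ or $\Pi(\QQ)$ is within $L/r$ in $L^1$ of a discrete path in the same set. By (\ref{lip}), passing to such paths changes $J$ by at most $L/r$.

When $t=0$, we have $f(\theta)=\Psi(S,q)$ for the discrete path $q$ with values $q_j$. At the point $\theta_0=(1,r^{-2}I,\ldots,r^{-2}I)$, we have
\begin{equation}\label{end}
|f(\theta_0)-F_N(S)|\leq L/r.
\end{equation}
Indeed, removing the linear fields costs $L/r$ by (\ref{grad}), and replacing $r\log\e\exp(\cdot/r)$ by $\e$ costs $L/r$ by Gaussian concentration.

The upper bound uses Guerra's interpolation \cite{Guerra} along a path that adapts to the overlaps, an idea of Barbier and Macris \cite{BMa}.

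\begin{lemma}\label{Lup}
If $S$ is $\delta$-regular, then $F_N(S)\leq\PP(S)+\Delta$. If, in addition, $\xi$ is convex on $\DD$, then $F_N(S)\leq J(S,\pi,\nabla\xi(\pi))+\Delta$ for all $\pi\in\Pi(\DD)$.
\end{lemma}

\begin{proof}
Let $\pi\in\Pi(\DD)$ be discrete, with values $\pi_j$. Starting from $\theta_0$, let $\theta(u)$ for $0\leq u\leq1$ be given by $t=1-u$ and
\[
\frac{dq_j}{du}=v_j(u):=\int_0^1\nabla\xi\bigl(\lambda\pi_j+(1-\lambda)\gamma_j(\theta(u))\bigr)d\lambda.
\]
The right hand side is continuous in $\theta$, belongs to $\QQ$ and is non-decreasing in $j$. Thus each $a_j$ can only increase, and its trace remains at most $L_0$. In particular, the Euler polygons stay in the region covered by Lemma \ref{Lover}, and Peano's theorem gives a solution there. By the definition of $v_j$,
\begin{equation}\label{chord}
\xi(\gamma_j)-\gamma_j\cdot v_j=\xi(\pi_j)-\pi_j\cdot v_j.
\end{equation}
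Hence (\ref{grad}) and Lemma \ref{Lover} give
\[
\frac d{du}f(\theta(u))\geq\frac1{2r}\sum_{j=1}^m\bigl(\xi(\pi_j)-\pi_j\cdot v_j(u)\bigr)-\Delta.
\]
Let $q\in\Pi(\QQ)$ be the discrete path with values $\int_0^1v_j(u)\,du$. It is within $L/r$ of the path at $u=1$. Integrating and using (\ref{end}), we get $J(S,\pi,q)\geq F_N(S)-\Delta$. In the convex case, take $v_j=\nabla\xi(\pi_j)$ instead, so that (\ref{chord}) holds with $\geq$.
\end{proof}

The lower bound needs only the tangent plane at $\theta_0$.

\begin{lemma}\label{Llow}
If $S$ is $\delta$-regular, then $\PP(S)\leq F_N(S)+\Delta$.
\end{lemma}

\begin{proof}
Let $q\in\Pi(\QQ)$ be discrete and let $\theta$ be the corresponding parameter with $t=0$. Put $s=\sqrt\delta$ and $\theta'=\theta_0-s(\theta-\theta_0)$, which belongs to $\Theta$ because $\delta$ is small. Since $(1+s)\theta_0=s\theta+\theta'$, regularity implies
\[
f(\theta)-f(\theta_0)\leq\frac{f(\theta_0)-f(\theta')+4\delta}s.
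\]
As a function of the amplitudes $(\sqrt t,a_1^{1/2},\ldots,a_m^{1/2})$, the function $f$ becomes convex after adding $L$ times their squared norm. The square roots are smooth near $\theta_0$ and the gradient of $f$ is bounded, so
\[
f(\theta')\geq f(\theta_0)-s\nabla f(\theta_0)\cdot(\theta-\theta_0)-L_rs^2.
\]
Together, these give $f(\theta)\leq f(\theta_0)+\nabla f(\theta_0)\cdot(\theta-\theta_0)+L_r\sqrt\delta$.

Let $\pi$ be the discrete path with values $\gamma_j(\theta_0)$. By (\ref{grad}), (\ref{end}) and Lemma \ref{Lover}, the last inequality implies that
\[
\Psi(S,q)\leq F_N(S)+\frac12\int_0^1\xi(\pi)\,dx-\frac12\int_0^1\pi\cdot q\,dx+\Delta.
\]
Since $\pi$ does not depend on $q$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Choose $r$ and then $\delta$ so that $\Delta\leq\eps/2$ for all large $N$, and take the partition $(S_i)$ from Lemma \ref{Ldec}. By Jensen's inequality, $F_N\geq0$. A negligible piece has $\PP(S_i)\leq-1$, and a regular piece has $\PP(S_i)\leq F_N(S_i)+\eps\leq F_N+\eps$ by Lemma \ref{Llow}. This is (b).

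In (a) we may take $S=B$, because replacing $\mu$ by $\mu(\cdot\mid S)$ shifts both sides by the same amount. By (\ref{union}), for large $N$ some piece satisfies $F_N\leq F_N(S_i)+\min(\eps,1)/2$. This piece is not negligible, so Lemma \ref{Lup} gives $F_N\leq\PP(S_i)+\eps\leq\PP(B)+\eps$. The formula (\ref{main}) follows from (a), (b) and (\ref{union}).

In the convex case, (a) follows in the same way from the second part of Lemma \ref{Lup}, and (b) holds because $\nabla\xi(\pi)\in\Pi(\QQ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
One of the sets in Theorem \ref{Th1}(b) has $\mu(S_i)\geq1/n$. For a discrete path $q$, the law of $\sigma$ under $\bE$ in the linear model on $B$ is invariant under the group, so it equals $\mu$. By (\ref{tilt}), $\Psi(S_i,q)\geq\Psi(B,q)-(r\log n)/N$. Therefore,
\[
\PP(B)\leq\PP(S_i)+\frac Lr+\frac{r\log n}N\leq F_N+\eps+\frac Lr+\frac{r\log n}N.
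\]
Take $r$ of the order $\sqrt N$. The opposite inequality is Theorem \ref{Th1}(a).
\end{proof}

\section{Suprema}\label{Ssup}

Theorem \ref{Th3} does not follow by simply lowering the temperature, because in high dimension arbitrarily small scales can carry a fixed proportion of the supremum. We will find a scale that contributes little, and absorb everything below it into the reference measure. Theorem \ref{Th1} will be used with $\QQ$ equal to the set of diagonal matrices between $0$ and $b$, so that only the diagonal of $\pi$ matters. It applies to any finite measure $\mu$, since normalization shifts all the quantities by the same constant.

We start with another expression for $W$. Given $q$, put $a(s)=a_j$ and $y(s)=y_j$ for $j-1<s\leq j$. Let $\mathcal B$ be a standard Brownian motion in $(\Reals^d)^\kappa$, and let $Z=\int_0^ma^{1/2}d\mathcal B$, which has the law of $b^{1/2}g$. The Bou\'e--Dupuis formula \cite{BD}, applied on each level as in \cite{AC}, states that the recursion with exponents $y_j$ started from a Lipschitz function $\varphi$ of the total field ends at
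\[
X_0=\sup_u\e\Bigl(\varphi\Bigl(Z+\int_0^myau\,ds\Bigr)-\frac12\int_0^my|a^{1/2}u|^2ds\Bigr),
\]
where the supremum is over bounded progressively measurable processes $u$. Completing the square and using that $|\sigma(k)|=1$, we get
\begin{equation}\label{control}
W(S,q)=\sup_u\e\sup_{\sigma\in S}\bigl(Z\cdot\sigma-c_u(\sigma)\bigr),\qquad c_u(\sigma)=\frac12\int_0^my|a^{1/2}(\sigma-u)|^2ds.
\end{equation}
In particular, $0\leq W(S,q)\leq Lw$, and $W$ can only increase when the exponents $y_j$ decrease.

\begin{lemma}\label{Lnet}
Let $\eta>0$ be small and let $h\geq w^2\geq1$. Suppose that $S\subseteq T$ is divided into at most $e^h$ cells of diameter at most $\omega=L\eta^2w/\sqrt h$. Choose a point $x$ in each cell $A$, let $\hat S$ be the set of these points, and put
\[
\beta=\frac h{\eta w},\qquad N=\beta^2,\qquad v(x)=\e\sup_{\sigma\in A}Z\cdot\sigma,\qquad\mu(x)=e^{\beta v(x)}.
\]
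Then $|\e\sup_SH-\beta F_N(\hat S)|\leq L\eta w$ and $|\GG(S)-\beta\PP(\hat S)|\leq L\eta w$.
\end{lemma}

\begin{proof}
We have $0\leq v\leq Lw$, and the parameters satisfy
\[
\omega\leq L\eta^2,\qquad\omega\sqrt h\leq L\eta^2w,\qquad h/\beta=\eta w,\qquad\beta\omega^2\leq L\eta^3w,\qquad w/\beta\leq\eta.
\]
By Taylor's formula and since all coordinates of $b$ are positive, for $\sigma,\tau$ in the same cell,
\[
\e\bigl(H(\sigma)-H(\tau)\bigr)^2=(1+O(\omega^2))\,\e\bigl(Z\cdot(\sigma-\tau)\bigr)^2.
\]
The Sudakov--Fernique inequality gives $|\e\sup_AH-v(x)|\leq L\omega^2w$. The fluctuations of $\sup_AH-H(x)$ are subgaussian with variance $L\omega^2$, and a union bound over the cells yields
\begin{equation}\label{cells}
\e\max_A\Bigl|\sup_AH-H(x)-v(x)\Bigr|\leq L\eta w.
\end{equation}
The same holds with $Z\cdot\sigma$ in place of $H(\sigma)$. Replacing a maximum over $\hat S$ by $\beta^{-1}\log\sum\exp(\beta\,\cdot)$ costs at most $h/\beta$, and the first claim follows.

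Next, suppose that all jumps of $q$ are in $(0,\beta]$. Let $W_\lambda$ be the expression in (\ref{control}) with $\lambda c_u$ in place of $c_u$, and let
\[
\hat W_\lambda=\sup_u\e\max_{x\in\hat S}\bigl(Z\cdot x+v(x)-\lambda c_u(x)\bigr).
\]
For $\sigma,\tau$ in the same cell, $c_u(\sigma)\leq(1+\eta)c_u(\tau)+L\beta\omega^2/\eta$. With (\ref{cells}) for $Z$, this shows that
\[
W_1\geq\hat W_{1+\eta}-L\eta w,\qquad\hat W_1\geq W_{1+\eta}-L\eta w.
\]
Both functions are convex in $\lambda\geq0$ and take values in $[0,Lw]$. Hence $W_{1+\eta}\geq W_1-L\eta w$, and similarly for $\hat W$, so $|W_1-\hat W_1|\leq L\eta w$.

Identify paths on $[0,1]$ with paths on $[0,\beta]$ by $y=\beta\zeta$. A jump at $\zeta=1$ does not affect $\Psi$, so in the definition of $\PP(\hat S)$ we may use only step paths that end at $b$. Replace the sum over $\hat S$ in $\Psi$ by the maximum and complete the square as in (\ref{control}). This gives
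\[
\beta\Psi(\hat S,q)=\hat W_1+\frac12\sum_jy_j\,a_j\cdot\one+\frac\beta2\bigl(\xi(\one)-b\cdot\one\bigr)+O(\eta w)
\]
and, therefore,
\begin{equation}\label{betaJ}
\beta J(\hat S,\pi,q)=W(S,q)+\frac12\int_0^\beta\bigl(\xi(\one)-\xi(\pi)-q\cdot(\one-\pi)\bigr)dy+O(\eta w).
\end{equation}

It remains to deal with the range $y>\beta$ in (\ref{Gdef}). Given $\pi$ on $[0,\beta]$, extend it by $\one$. For any $q$, moving the jumps that lie beyond $\beta$ to $\beta$ does not decrease $W$ and does not change the integral. By (\ref{betaJ}), $\GG(S)\leq\beta\PP(\hat S)+L\eta w$.

Conversely, $\pi\equiv\one$ shows that $\GG(S)\leq Lw$. For any $\pi$, a path $q$ with a single jump placed after $\pi$ reaches $\one$ shows that the supremum in (\ref{Gdef}) is at least
\[
\frac12\int_0^\infty\bigl(\xi(\one)-\xi(\pi)\bigr)dy\geq\frac1L\int_0^\infty|\one-\pi|\,dy.
\]
Thus we may restrict the infimum to $\int|\one-\pi|\,dy\leq Lw$. By monotonicity, $|\one-\pi(y)|\leq L\eta$ for $y\geq\beta$. If $q=b$ on $[\beta,\infty)$, the integrand in (\ref{Gdef}) is $O(|\one-\pi|^2)$ there, and its integral over this range is $O(\eta w)$. By (\ref{betaJ}) again, $\GG(S)\geq\beta\PP(\hat S)-L\eta w$.
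\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
By the majorizing measure theorem \cite{Tbook}, there are partitions $\mathcal A_i$ of $T$ with $|\mathcal A_i|\leq2^{2^i}$ such that the cells $A_i(\sigma)\ni\sigma$ satisfy
\[
\sum_{i\geq0}2^{i/2}\diam A_i(\sigma)\leq Lw\quad\mbox{for all }\sigma\in T.
\]
Let $i_0$ be the smallest integer with $2^{i_0}\geq w^2$. For $i_0\leq i\leq i_0+\eta^{-2}$, let $T_i$ be the union of the cells of $\mathcal A_i$ of diameter at most $L\eta^2w2^{-i/2}$. By the pigeonhole principle, these sets cover $T$. Lemma \ref{Lnet} applies to every subset of $T_i$ with $h=2^i$, and then $1\leq\beta/w\leq C(\eta)$ for a constant depending only on $\eta$. We use Theorem \ref{Th1} with $\eps=\eta/C(\eta)$, which is possible when $w$ is large enough.

Let $S\subseteq T$. Theorem \ref{Th1}(a) and Lemma \ref{Lnet} give $\e\sup_{S\cap T_i}H\leq\GG(S\cap T_i)+L\eta w$. By Gaussian concentration, the expected supremum over a union of $n$ sets exceeds the largest of their expected suprema by at most $L\sqrt{\log n}$. Hence $\e\sup_SH\leq\GG(S)+L\eta w$ for large $w$. For the same reason, every partition $(S_j)$ of $T$ into at most $w$ sets satisfies
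\[
\e\sup_TH\leq\max_j\GG(S_j)+L\eta w.
\]
In the other direction, partition each $\hat T_i$ as in Theorem \ref{Th1}(b), and take the corresponding unions of cells. By Lemma \ref{Lnet}, this gives a cover of $T$ by at most $n=n(\eta)$ sets $S_j$ with
\[
\GG(S_j)\leq\e\sup_TH+L\eta w.
\]
Since $\GG$ is monotone, the sets can be made disjoint. This proves the first two assertions.

Finally, suppose that $T$ is an orbit. Taking closures does not change $\GG$, and one of the closed sets $S_j$ has invariant measure at least $1/n$. Moving the jumps of $q$ that lie below $1$ to $1$ changes $W$ by at most $L$, by Gaussian concentration on each level, so suppose that $y_1\geq1$. Tilt the fields by $\prod_ie^{y_i(X_i-X_{i-1})}$, using the recursion for $T$. The maximizer of the total field over $T$ is almost surely unique, and its law under the tilted measure is invariant. When it belongs to $S_j$, the suprema over $S_j$ and $T$ agree. The argument that gave the lower bound in (\ref{tilt}) now shows that $W(S_j,q)\geq W(T,q)-\log n$. Therefore, $\GG(T)\leq\GG(S_j)+L+\log n$, which proves the last assertion.
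\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} Auffinger, A., Chen, W.-K.: The Parisi formula has a unique minimizer. Comm. Math. Phys. \textbf{335}, 1429--1444 (2015)

\bibitem{BMa} Barbier, J., Macris, N.: The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. Probab. Theory Related Fields \textbf{174}, 1133--1185 (2019)

\bibitem{BD} Bou\'e, M., Dupuis, P.: A variational representation for certain functionals of Brownian motion. Ann. Probab. \textbf{26}, 1641--1659 (1998)

\bibitem{BM} Boursier, J., Mourrat, J.-C.: Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350 (2026)

\bibitem{Cs} Chen, H.-B.: Free energy of spherical vector spin glasses. arXiv:2611.00710 (2026)

\bibitem{CHI} Chen, H.-B., Ho, F.-H., Issa, V.: Free energy of non-convex vector spin glasses. arXiv:2610.18744 (2026)

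\bibitem{CIM} Chen, H.-B., Issa, V., Mourrat, J.-C.: Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636 (2026)

\bibitem{CM} Chen, H.-B., Mourrat, J.-C.: On the free energy of vector spin glasses with nonconvex interactions. Probab. Math. Phys. \textbf{6} (2025)

\bibitem{CMs} Chen, H.-B., Mourrat, J.-C.: Free energy of non-convex multi-species spherical spin glasses. arXiv:2609.32710 (2026)

\bibitem{Chevet} Chevet, S.: S\'eries de variables al\'eatoires gaussiennes \`a valeurs dans $E\hat\otimes_\eps F$. Application aux produits d'espaces de Wiener abstraits. S\'eminaire sur la G\'eom\'etrie des Espaces de Banach, Exp. 19, \'Ecole Polytechnique (1978)

\bibitem{CE} Cordero-Erausquin, D.: On matrix-valued log-concavity and related Pr\'ekopa and Brascamp--Lieb inequalities. Adv. Math. \textbf{351}, 96--116 (2019)

\bibitem{Gordon} Gordon, Y.: Some inequalities for Gaussian processes and applications. Israel J. Math. \textbf{50}, 265--289 (1985)

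\bibitem{Guerra} Guerra, F.: Broken replica symmetry bounds in the mean field spin glass model. Comm. Math. Phys. \textbf{233}, 1--12 (2003)

\bibitem{Ho} Ho, F.-H.: Convergence of the free energy of vector spin glasses with non-convex interactions. arXiv:2609.39307 (2026)

\bibitem{M1} Mourrat, J.-C.: Nonconvex interactions in mean-field spin glass models. Probab. Math. Phys. \textbf{2}, 281--339 (2021)

\bibitem{M2} Mourrat, J.-C.: Free energy upper bound for mean-field vector spin glasses. Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{59}, 1143--1182 (2023)

\bibitem{SKmodel} Panchenko, D.: The Sherrington-Kirkpatrick Model. Springer, New York (2013)

\bibitem{PVS} Panchenko, D.: Free energy in the mixed $p$-spin models with vector spins. Ann. Probab. \textbf{46}, 865--896 (2018)

\bibitem{Parisi} Parisi, G.: Infinite number of order parameters for spin-glasses. Phys. Rev. Lett. \textbf{43}, 1754--1756 (1979)

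\bibitem{Raufi} Raufi, H.: Log concavity for matrix-valued functions and a matrix-valued Pr\'ekopa theorem. Preprint (2013)

\bibitem{Stojnic} Stojnic, M.: Fully lifted random duality theory. Preprint (2023)

\bibitem{TPF} Talagrand, M.: The Parisi formula. Ann. of Math. (2) \textbf{163}, 221--263 (2006)

\bibitem{Tbook} Talagrand, M.: Upper and Lower Bounds for Stochastic Processes. Springer, Heidelberg (2014)

\end{thebibliography}
\end{document}
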